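# Congruences and the $p$-parity conjecture for arbitrary reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd. T. and V. Dokchitser proved the $p$-parity conjecture for the Artin twists of an abelian variety that arise from regulator constants, under hypotheses on its reduction and polarisation. We remove all these hypotheses and enlarge the class of twists. More generally, we show that the $p$-parity conjecture for a pure symplectic Galois representation, of any rank over any number field, depends only on its semisimplified reduction modulo $p$. The main step is the compatibility of Mazur–Rubin local constants with local $\varepsilon$-constants at $\ell=p$, in every rank and over every $p$-adic field.

## 1. Introduction

Throughout, $p$ is an odd prime, and we fix an isomorphism $\bar{\mathbb Q}_p\cong\mathbb C$.

### 1.1. Twists of abelian varieties

Let $F/K$ be a Galois extension of number fields with group $G$, and let $A/K$ be an abelian variety. Let $\mathcal X_p(A/F)$ be the dual of the $p^\infty$-Selmer group, tensored with $\mathbb Q_p$. For a self-dual representation $\tau$ of $G$, the $p$-parity conjecture states that
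$$(-1)^{\langle\tau,\mathcal X_p(A/F)\rangle}=w(A/K,\tau).\tag{1.1}$$

Let $\Theta=\sum n_iH_i$ be a relation between permutation representations of $G$. The regulator constant of a self-dual $\mathbb Q_p[G]$-module $\varrho$ is
$$\mathcal C_\Theta(\varrho)=\prod_i\det\bigl(|H_i|^{-1}b\mid\varrho^{H_i}\bigr)^{n_i}\in\mathbb Q_p^\times/\mathbb Q_p^{\times2},$$
where $b$ is any non-degenerate invariant bilinear form. Let $\mathbf T_{\Theta,p}$ be the set of self-dual $\tau$ with $\langle\tau,\varrho\rangle\equiv\operatorname{ord}_p\mathcal C_\Theta(\varrho)\pmod2$ for all such $\varrho$.

The main theorem of [DD] (Theorem 1.6) proves (1.1) for $\tau\in\mathbf T_{\Theta,p}$ in two cases:

* $A$ is principally polarised, and its primes of unstable reduction have cyclic decomposition groups in $F/K$.
* $A$ is an elliptic curve, and this condition holds at the additive primes above $2$ and $3$.

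**Theorem A.** *Let $A/K$ be any abelian variety and $F/K$ any finite Galois extension.*

1. *Formula (1.1) holds for every $\Theta$ and every $\tau\in\mathbf T_{\Theta,p}$.*
2. *It holds for every orthogonal $\tau$ such that $\langle\tau,P\otimes\mathbb Q_p\rangle$ is even for all self-dual finitely generated projective $\mathbb Z_p[G]$-modules $P$.*
3. *Let $Q$ be a normal $p$-subgroup of $G$. If (1.1) holds for all orthogonal representations of $G/Q$, then it holds for all orthogonal representations of $G$.*

Part (2) covers twists that lie in no $\mathbf T_{\Theta,p}$ (Remark 6.2). Part (3) extends [DD, Theorem 1.11], where $G/Q$ is abelian.

### 1.2. The general theorems

Let $E/\mathbb Q_p$ be a finite extension, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbb F$. We enlarge $E$ when convenient. Write $U^\vee=U^*(1)$. A Galois representation $V$ is *symplectic* if it is given a perfect alternating equivariant pairing $V\times V\to E(1)$. The Hodge–Tate weight of $E(1)$ is $1$, and uniformisers correspond to geometric Frobenius elements.

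Let $K/\mathbb Q_\ell$ be finite, and let $V$ be a symplectic representation of $G_K$, de Rham if $\ell=p$. Let $\varepsilon(V)=\pm1$ be the $\varepsilon$-constant of its Weil–Deligne representation. Put $\hat\varepsilon(V)=\varepsilon(V)$ if $\ell\ne p$. If $\ell=p$, put
$$\hat\varepsilon(V)=\varepsilon(V)\prod_{k>0}(-1)^{k-1},$$
as in [BKNO]. Here $k$ runs over the positive Hodge–Tate weights at all embeddings of $K$, with multiplicity. For $\ell=p$, call $V$ *pole-free* if $D_{\rm cris}(V)^{\varphi=1}=0$. This says that the local $L$-factor has no pole at the centre. It holds whenever the Weil–Deligne representation is pure.

For a stable lattice $T$, let $L(T)$ be the image of $H^1_f(K,T)$ in $H^1(K,T/\varpi)$. If $T$ is self-dual, $L(T)$ is Lagrangian for the Tate pairing, which is symmetric. Given self-dual $T,T'$ and an equivariant isometry $T/\varpi\cong T'/\varpi$, the Mazur–Rubin constant is
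$$\delta(T,T')=\dim_{\mathbb F}L(T)/(L(T)\cap L(T'))\bmod 2.$$

Over a number field $K$, call $V$ *admissible* if it is symplectic, unramified almost everywhere, and de Rham and pole-free above $p$. Its root number is
$$w(V)=\prod_{v\mid\infty}(-1)^{\dim V/2}\prod_{v\nmid\infty}\hat\varepsilon(V|_{G_{K_v}}).$$
The $p$-parity conjecture for $V$ states that $(-1)^{\dim H^1_f(K,V)}=w(V)$. For orthogonal $\tau$, the representation $V_p(A)\otimes\tau$ is admissible and this conjecture is (1.1). This uses the purity and strict compatibility of Tate modules [BCGP, Proposition 2.8.1].

**Theorem B.** *Let $V,V'$ be admissible representations over a number field.*

1. *If $\bar V^{\rm ss}\cong U\oplus U^\vee$ for some $\bar{\mathbb F}_p$-representation $U$, then the $p$-parity conjecture holds for $V$.*
2. *If $\bar V^{\rm ss}\cong\bar V'^{\rm ss}$, then the conjectures for $V$ and $V'$ are equivalent.*

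**Theorem C.** *Let $K/\mathbb Q_p$ be finite. Let $T,T'$ be self-dual lattices in pole-free symplectic de Rham representations $V,V'$ of $G_K$. For every equivariant isometry $T/\varpi\cong T'/\varpi$,*
$$(-1)^{\delta(T,T')}=\hat\varepsilon(V)/\hat\varepsilon(V').$$

**Corollary D.** *The $p$-parity conjecture holds for every Hilbert newform with trivial central character and even weights $\ge2$, over every totally real field.*

### 1.3. Previous results

For elliptic curves in dihedral extensions, the restrictions of [DD] were removed in [LR] and [DD2]. Betts and V. Dokchitser [BD] weakened the hypotheses for $p=2$, keeping the condition at unstable primes.

The question answered by Theorem C is due to Mazur and Rubin [MR]. The best earlier results that I know are these.

* Nekovář [Ne1] settled $\ell\ne p$ and two special cases with $\ell=p$. In [Ne2] he treated representations that become Barsotti–Tate over a tame abelian extension, and proved Corollary D in parallel weight two.
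* Burungale, Kobayashi, Nakamura and Ota [BKNO] proved Theorem C for $K=\mathbb Q_p$ in rank two. When $p$ splits completely, they deduced invariance under congruences in rank two, and Corollary D for residually irreducible forms.
* Garai, Jha and Shekhar [GJS] proved invariance under congruences in any rank for pure Panchishkin representations. They assume compatible filtrations and a cotorsion Selmer group with $\mu=0$.
* Theorem B(1) was known for elliptic curves with a $p$-isogeny [Ce]. For abelian varieties with a suitable isogeny it was known under conditions at $p$ [CFKS].

The new feature is that the rank, the base field, the weights and the ramification at $p$ are all arbitrary. We prove nothing for $p=2$. We also need pole-freeness, which [BKNO] do not need in their case. It is automatic in Theorem A and Corollary D.

### 1.4. Method

We build a substitute for Kato's conjectural local $\varepsilon$-isomorphism, defined only modulo principal units. It is the leading term of a determinant on a circle near the boundary of weight space. This gives an invariant that detects $\delta$ and makes sense for non-étale $(\varphi,\Gamma)$-modules. We may therefore change the Hodge filtration freely, and Brauer induction then reduces the computation to CM characters.

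The link between $\varepsilon$-isomorphisms and $\delta$ comes from [BKNO]. The use of $D^{\psi=0}$ follows Colmez [Co], Kedlaya–Pottharst–Xiao [KPX] and Nakamura [Na2]. The change of filtration is modelled on [Na1] and [IN].

## 2. Preliminaries

### 2.1. Arithmetic results used

Let $\tilde U$ be a lattice in a local Galois representation, de Rham if $\ell=p$. Let $a$ be its number of positive Hodge–Tate weights, with $a=0$ if $\ell\neq p$. The following formulas are standard:
$$L(\tilde U^\vee)=L(\tilde U)^\perp,\qquad \dim L(\tilde U)=h^0(\tilde U/\varpi)+a,\qquad \hat\varepsilon(\tilde U\oplus\tilde U^\vee)=(-1)^a\det\tilde U(-1).\tag{2.1}$$

**(G1)** (Flach, Mazur–Rubin; see [MR, Theorem 1.4] and [Ne1].) Let $T$ be a self-dual lattice in an admissible $V$, and put $M=T/\varpi$. Let $L'_v\subset H^1(K_v,M)$ be Lagrangians, equal to $L(T_v)$ for almost all $v$. Then
$$\dim H^1_f(K,V)\equiv\dim\mathrm{Sel}_{L'}(M)-h^0(K,M)+\sum_v\dim\frac{L(T_v)}{L(T_v)\cap L'_v}\pmod 2.$$

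**(G2)** [Ne1] The formula of Theorem C holds for all symplectic representations over a finite extension of $\mathbb Q_\ell$, $\ell\ne p$.

**(G3)** [Ne2] For odd $p$, the $p$-parity conjecture holds for Hilbert newforms of parallel weight two and trivial central character.

### 2.2. $(\varphi,\Gamma)$-modules over $\mathbb Q_p$

Let $\mathcal R$ be the Robba ring over $E$ in the variable $\pi$, and put $t=\log(1+\pi)$. Write $\Gamma=\Delta\times\Gamma_1$ with $|\Delta|=p-1$, and let $\chi$ be the cyclotomic character. Define $\sigma,\gamma\in\Gamma$ by $\chi(\sigma)=-1$ and $\chi(\gamma)=\exp p$. Put
$$X=\gamma-1,\qquad \Lambda=\mathcal O[[X]],\qquad\nabla=p^{-1}\log(1+X).$$
Let $\mathcal H$ be the ring of $E$-analytic functions on $|X|<1$, and let $\iota$ be the involution $\gamma\mapsto\gamma^{-1}$. For a Laurent series $b(Z)$, write $\operatorname{Res}_Zb=\operatorname{res}(b\,dZ/(1+Z))$.

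Let $D$ be a $(\varphi,\Gamma)$-module of rank $r$ over $\mathcal R$. Write $D^{\rho}$ for its sections on $\rho\le|\pi|<1$.

**(P1) Iwasawa cohomology** ([KPX, §4.4], [CC]). The complex $C(D)=[D^\Delta\xrightarrow{\psi-1}D^\Delta]$, in degrees $1$ and $2$, is perfect over $\mathcal H$. Its first cohomology $H(D)$ has rank $r$, and its second is torsion. Its derived reduction modulo $X$ is $R\Gamma(D)$.

The same holds over $\Lambda$ for a Galois lattice $T$, and over $\mathbb F[[X]]$ for $M=T/\varpi$, using Fontaine's modules. The complex $C(T)$ base changes to $C(M)$ and to $C(D_{\rm rig}(T[1/p]))$. Elements of $H(T)$ are overconvergent.

Let
$$\mathcal L(D)\subset\textstyle\bigwedge^r\bigl(H(D)\otimes\operatorname{Frac}\mathcal H\bigr)$$
be the determinant of $C(D)[1]$. It is free of rank one over $\mathcal H$ and multiplicative in exact sequences. Define $\mathcal L(T)$ and $\mathcal L(M)$ in the same way.

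**(P2) Duality** ([KPX, Theorem 3.1.1, Definition 4.2.8, Proposition 4.2.9, §4.4]). Write $x\cdot y\in\mathcal R$ for the evaluation pairing on $D\times D^\vee$, and put $\{x,y\}=\operatorname{Res}_\pi(x\cdot y)$. This pairing is $\Gamma$-invariant, and $\varphi$ and $\psi$ are adjoint.

The Robba ring in $X$ acts on $D^{\psi=0}$. There is an $\iota$-sesquilinear pairing $\langle\ ,\ \rangle:H(D)\times H(D^\vee)\to\mathcal H$ such that, for all $\lambda$ in that Robba ring,
$$\operatorname{Res}_X(\lambda\langle x,y\rangle)=(p-1)^{-1}\{\lambda(1-\varphi)x,(1-\varphi)y\}.\tag{2.2}$$
It interpolates Tate duality. Its value $(\ ,\ )$ at $X=0$ is the Tate pairing times a non-zero constant independent of $D$. Up to a unit, it is induced by the perfect duality between $C(D)$ and $C(D^\vee)$. Hence generators $\ell,\ell'$ of $\mathcal L(D),\mathcal L(D^\vee)$ satisfy
$$\langle\ell,\ell'\rangle\in\mathcal H^\times=\Lambda[1/p]^\times.$$

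**(P3) De Rham modules** [Be]. There is an exact tensor equivalence between de Rham $(\varphi,\Gamma)$-modules and filtered $(\varphi,N,G_{\mathbb Q_p})$-modules. Étale modules correspond to weakly admissible ones. Thus, for $E$ large, a de Rham $D$ amounts to a Weil–Deligne representation $W$ and an arbitrary filtration on the $r$-dimensional $E$-space $D_{\rm dR}$.

The module $D[1/t]$ depends only on $W$. If a basis $v_i$ splits the filtration with weights $k_i$, then the completed stalks of $D$ at the zeros of $t$ near the boundary are spanned by the $t^{k_i}v_i$.

The module $\det D$ has a generator $\omega$, unique up to $E^\times$, that is an eigenvector for $\varphi$ and $\Gamma$. We call it an *eigengenerator*. It satisfies
$$\sigma\omega=\operatorname{sg}(D)\,\omega,\qquad \operatorname{sg}(D)=(-1)^{\sum k_i}\det W(-1).\tag{2.3}$$

**Lemma 2.1** (cf. [Na1]). *Let $D_0\subset D$ be obtained by raising the weight of one $v_i$ from $k$ to $k+1$. Then $\mathcal L(D_0)=(\nabla-k)\mathcal L(D)$.*

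*Proof.* We have
$$D/D_0=\varinjlim_m\prod_{j\ge m}\bigl(E\otimes\mathbb Q_p(\mu_{p^j})\bigr)t^kv_i,$$
and $\psi$ acts by $(x_j)\mapsto(p^{-1}\operatorname{Tr}x_{j+1})$. Traces are surjective, so $\psi-1$ is surjective. By the normal basis theorem, the $\Delta$-invariant part of its kernel is a product in which each finite-order twist of $\chi^k|_{\Gamma_1}$ occurs once. This module is $\mathcal H/(\nabla-k)$. ∎

Write $W_{(\lambda)}$ for the generalised $\lambda$-eigenspace of Frobenius $\varphi$ on the inertia invariants $W^I$. Call $W$, or $D$, *pole-free* if $N:W_{(1)}\to W_{(1/p)}$ is bijective. Equivalently, $D_{\rm cris}^{\varphi=1}$ vanishes for both $D$ and $D^\vee$. This agrees with §1.2 in the symplectic case. Pole-free representations are closed under kernels, cokernels, extensions and $\vee$.

**(P4)** [Na1, §2] If $D$ is pole-free, then $H^0(D)=H^2(D)=0$. Moreover $\exp:D_{\rm dR}/\mathrm{Fil}^0\to H^1_f(D)$ is a functorial isomorphism, and $H^1_f(D^\vee)=H^1_f(D)^\perp$.

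Consequently $H^1$ and $H^1_f$ are exact on pole-free modules. For such $D$, the localisation $H(D)_{(X)}$ is free with reduction $H^1(D)$, and $\mathcal L(D)/X=\bigwedge^rH^1(D)$.

## 3. Leading terms near the boundary

### 3.1. The construction

Take $p^{-1/(p-1)}<\rho<1$ with $\rho\notin p^{\mathbb Q}$. Let $B(Z,\rho)$ be the ring of series $\sum_{i\in\mathbb Z}a_iZ^i$ over $E$ with $|a_i|\rho^i\to0$ as $|i|\to\infty$. Give it the norm $\max|a_i|\rho^i$. Every non-zero element has a unique dominant monomial, so this ring is a field.

The *leading term* $\operatorname{lt}(b)$ is that monomial, with its coefficient taken modulo principal units. Its exponent is $\deg b$. Write $b\sim b'$ if the leading terms agree.

We also allow coefficients in $\mathbb F$ with the trivial absolute value, so that $B(Z,\rho)=\mathbb F((Z))$. We compare leading terms in the two settings by Teichmüller lifts.

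For $n\ge1$ put $q=p^{n-1}$, $\gamma_n=\gamma^q$ and $Y=\gamma_n-1$. Set
$$B_\pi=B(\pi,\rho),\qquad B_Y=B(Y,\rho),\qquad B_X=B(X,\rho^{1/q}).$$
In $B_X$ we have $Y\sim X^q$, and so $B_X=\bigoplus_{0\le j<q}\gamma^jB_Y$. The trace formula for residues gives, for $b\in B_Y$,
$$\operatorname{Res}_X(b)=\operatorname{Res}_Y(b),\qquad\operatorname{Res}_X(\gamma^jb)=0\quad(q\nmid j).\tag{3.1}$$

A statement holds *eventually* if it holds for all such $\rho$ close enough to $1$, and for all $n$ large enough in terms of $\rho$. Every $u\in\mathcal H^\times$ satisfies $u\sim u(0)$ in $B_X$. For fixed $k$ we eventually have $\nabla-k\sim\nabla$, because $\nabla$ is unbounded.

Let $D$ be a $(\varphi,\Gamma)$-module over $\mathcal R$ or over $\mathbb F((\pi))$. In the first case let $D_\rho$ be its restriction to the circle $|\pi|=\rho$. In the second put $D_\rho=D$. Either way, $D_\rho$ is a $B_\pi$-vector space. Define
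$$\operatorname{pr}(x)=\psi^n\bigl((1+\pi)^{-1}x\bigr),\qquad u_n=(\chi(\gamma_n)-1)/p^n.$$
Then $\operatorname{pr}\circ\varphi=0$ and $\operatorname{pr}(\gamma_nx)=(1+\pi)^{u_n}\gamma_n\operatorname{pr}(x)$. Accordingly, we let $Y$ act on $D_\rho$ by
$$Yv=(1+\pi)^{u_n}\gamma_nv-v.$$

**Lemma 3.1.** *Fix $\rho$ and a basis $e_1,\dots,e_r$ of $D_\rho$, and use the associated supremum norm. For large $n$, the action of $Y$ extends to $B_Y$, and*
$$\|b(Y)-b(\pi)\|\le o(1)\,|b|\qquad(n\to\infty),$$
*uniformly in $b$. The $e_i$ then form an orthonormal $B_Y$-basis. A fixed change of basis $g\in \mathrm{GL}_r(B_\pi)$ has determinant $\sim(\det g)(Y)$ over $B_Y$ for large $n$.*

*Proof.* For $b\in B_\pi$ we have $|\gamma_nb-b|\le|\gamma_n(\pi)/\pi-1|\,|b|$. Also $\gamma_n\pi\to\pi$, $\gamma_ne_i\to e_i$ and $u_n\to1$. So $Y\to\pi$ in operator norm.

For large $n$, a geometric series shows that $Y$ is invertible and that $\|Y^i-\pi^i\|\le\|Y-\pi\|\rho^{i-1}$ for all $i\in\mathbb Z$. This gives the estimate. The map $(b_i)\mapsto\sum b_i(Y)e_i$ therefore differs by $o(1)$ from the isometric isomorphism $(b_i)\mapsto\sum b_i(\pi)e_i$. The other assertions follow. ∎

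Put $\widetilde D=B_X\otimes_{B_Y}D_\rho$, and define
$$\kappa(x)=\sum_{0\le j<q}\gamma^j\otimes\operatorname{pr}(\gamma^{-j}x)\in\widetilde D.$$
In characteristic zero, the finitely generated module $H(D)$ lies in some $D^{\rho_0}$ that is stable under $\psi$ and $\Gamma$. For $\rho>\rho_0$, the map $\kappa$ is defined on $D^{\rho_0}$. It is continuous and commutes with $\gamma$, so it is $\mathcal H$-linear. In characteristic $p$ it is $\mathbb F[[X]]$-linear. In both cases $\kappa(x)=\kappa((1-\varphi)x)$ for $x\in H(D)$.

Let $\ell$ generate $\mathcal L(D)$, and let $\omega=e_1\wedge\dots\wedge e_r$ generate $\det D$. Define $f(\ell,\omega)\in B_X$ by
$$\bigl(\textstyle\bigwedge^r\kappa\bigr)(\ell)=f(\ell,\omega)\,(1\otimes e_1)\wedge\dots\wedge(1\otimes e_r).$$
This element is eventually non-zero. In characteristic zero this follows from (3.3) below. In characteristic $p$, the kernel of $\kappa$ on $H(D)$ lies in the finite group $D^{\varphi=1}$.

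By Lemma 3.1, two bases with the same wedge $\omega$ eventually give the same leading term. We identify leading terms that eventually agree. These germs form an abelian group. By construction, $\operatorname{lt}f$ is multiplicative in exact sequences and unchanged on enlarging $E$.

### 3.2. Three properties

**Lemma 3.2 (duality).** *Let $D$ be de Rham, with eigengenerator $\omega$. Let $\omega'$ be the dual generator of $\det D^\vee$. For generators $\ell,\ell'$ of $\mathcal L(D),\mathcal L(D^\vee)$, eventually*
$$f(\ell,\omega)\,\iota f(\ell',\omega')\sim(-1)^r\operatorname{sg}(D)\,\langle\ell,\ell'\rangle(0).$$

*Proof.* For $\rho_0$ near $1$ and $n$ large, $Y$ is bijective on $D^{\rho_0}$, as in [KPX, Theorem 3.1.1]. Indeed, use the basis $\varphi^j(e_i)$ on the annulus with radii $\rho_0^{1/p^j}$ and $\rho_0^{1/p^{j+1}}$. Then $\|\gamma_n-1\|<|\pi|$ on every circle, so the geometric series for $Y^{-1}$ converges on every such annulus. Thus negative powers of $Y$ do not depend on the circle.

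Put $[v,w]=\{v,\sigma w\}$. This pairing on $D_\rho\times D_\rho^\vee$ is invariant under $1+Y$. Let $e'_j$ be the basis dual to $e_i$, and set
$$h_{ij}=(1+Y)\sum_{m\in\mathbb Z}[Y^me_i,e'_j]\,Y^{-m-1}.$$
If the operator $Y^m$ inside the bracket is replaced by $\pi^m$, this series becomes $(e_i\cdot\sigma e_j')(Y)$. Apply Lemma 3.1 at $\rho$ and at a radius on each side of $\rho$. It shows that eventually $h_{ij}\in B_Y$, and that
$$h_{ij}=(e_i\cdot\sigma e'_j)(Y)+o(1).\tag{3.2}$$

Let $h:\widetilde D\times\widetilde{D^\vee}\to B_X$ be the sesquilinear form with matrix $(h_{ij})$. By continuity, $\operatorname{Res}_Yh(v,w)=[v,w]$ on $D_\rho\times D_\rho^\vee$.

Now let $x,y$ be $\Delta$-invariant and killed by $\psi$. We have
$$x=\sum_{g\in\Gamma/\Gamma_1^q}g\bigl((1+\pi)\varphi^n\operatorname{pr}(g^{-1}x)\bigr),\qquad \psi^n((1+\pi)y)=\sigma\operatorname{pr}(y).$$
When the components of $x$ and $y$ converge on $\rho_0\le|\pi|<1$, adjunction and (3.1) give
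$$\{x,y\}=(p-1)\sum_{0\le j<q}[\operatorname{pr}\gamma^{-j}x,\operatorname{pr}\gamma^{-j}y]=(p-1)\operatorname{Res}_Xh(\kappa x,\kappa y).$$
Compare this with (2.2) for $\lambda=\gamma^jY^m$. These elements span a dense subspace of $B_X$. Hence $\langle x,y\rangle=h(\kappa x,\kappa y)$ on $H(D)\times H(D^\vee)$. Taking determinants,
$$f(\ell,\omega)\,\iota f(\ell',\omega')\det(h_{ij})=\langle\ell,\ell'\rangle\in\mathcal H^\times.\tag{3.3}$$

So far $D$ and its basis were arbitrary. For an eigengenerator, $\det(e_i\cdot\sigma e'_j)=(-1)^r\operatorname{sg}(D)$. Now use (3.2). ∎

**Lemma 3.3 (reduction).** *Let $T$ be a Galois lattice. Let $\ell$ generate $\mathcal L(T)$, and let $\omega$ be the wedge of a basis $e_i$ of its integral overconvergent $(\varphi,\Gamma)$-module. Then eventually $f(\ell,\omega)\sim f(\bar\ell,\bar\omega)$.*

*Proof.* A superscript $\circ$ denotes series with coefficients in $\mathcal O$. These form closed subrings, on which reduction modulo $\varpi$ is continuous.

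The group $\bigoplus B_\pi^\circ e_i$ is closed and stable under $\gamma_n$ and $\pi^{\pm1}$. By the geometric series it is stable under $Y^{\pm1}$. Successive approximation, using Lemma 3.1, shows that it equals $\bigoplus B_Y^\circ e_i$. So for $x\in H(T)$, the coordinates of $\kappa(x)$ lie in $B_X^\circ$ and reduce to those of $\kappa(\bar x)$.

By (P1), the localisation of $C(T)$ at $(\varpi)$ is a free module in degree one. Hence $\ell=u\,x_1\wedge\dots\wedge x_r$ with $x_i\in H(T)$ and $u\in\Lambda_{(\varpi)}^\times$, compatibly with reduction. Eventually $u\in B_X^\circ$. Thus $f=f(\ell,\omega)$ lies in $B_X^\circ$ and reduces to $f(\bar\ell,\bar\omega)\ne0$.

The same applies to $T^\vee$, and the $h_{ij}$ have coefficients in $\mathcal O$. By (3.3), $f$ is a unit of $B_X^\circ[1/p]$. It therefore has no zeros on $\rho^{1/q}\le|X|<1$, so its dominant monomial is the same on all these circles. Near radius $1$, this is the first monomial with a unit coefficient. ∎

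**Lemma 3.4 (degree zero).** *If $D$ is de Rham and $\omega$ is an eigengenerator, then eventually $\deg f(\ell,\omega)=0$.*

*Proof.* **Step 1: the analogue over $\mathbb F((\pi))$.** Choose a $\Gamma$-stable $\mathbb F[[\pi]]$-lattice $\mathcal N\subset D$ with $\varphi\mathcal N\subset\pi\mathcal N$. Let $\det\mathcal N$ be generated by $\pi^a\omega$. Put $\mathcal N_j=\mathbb F[[\pi]]\varphi^j\mathcal N$. Since $\omega$ is an eigenvector of $\varphi$,
$$\dim\mathcal N/\mathcal N_j=a(p^j-1).$$

Write $x\in\mathcal N_1$ as $x_0+\varphi y$, with $\psi x_0=0$ and $y\in\mathcal N$. Then $(\psi-1)x=(1-\varphi)y-x_0$, and $1-\varphi$ is bijective on $\mathcal N$. So $\psi-1:\mathcal N_1\to\mathcal N$ is surjective, and $1-\varphi$ identifies its kernel with $\mathcal N_1^{\psi=0}$. Let $H_0$ be the $\Delta$-invariants of this kernel. Projection to $(1+\pi)\varphi D$ identifies $H_0$ with $(1+\pi)\varphi\mathcal N$.

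For large $c$, the operator $\psi$ preserves $\pi^{-c}\mathcal N$ and is locally nilpotent on $D/\pi^{-c}\mathcal N$. Hence $\psi-1:D/\mathcal N_1\to D/\mathcal N$ has finite kernel and cokernel. Their difference, as a virtual $\Delta$-module, is $[\mathcal N/\mathcal N_1]$.

Now $\varphi$ induces a $\Delta$-isomorphism $\mathcal N/\pi\mathcal N\cong\mathcal N_1/\pi\mathcal N_1$. So $[\mathcal N/\mathcal N_1]=[\pi\mathcal N/\pi\mathcal N_1]$, which means that this class is invariant under twisting by $\chi|_\Delta$. It therefore contains every character of $\Delta$ exactly $a$ times. Thus
$$\mathcal L(D)=X^{-a}\det H_0.$$

The map $\kappa$ sends $(1+\pi)\varphi\mathcal N_{n-1}$ onto $\mathbb F[[X]]\otimes_{\mathbb F[[Y]]}\mathcal N$. By Lemma 3.1, the determinant of this lattice has degree $aq$ relative to $\omega$. The lattice has colength $a(q-1)$ in $\kappa(H_0)$. Therefore
$$\deg f=aq-a(q-1)-a=0.$$
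By Lemma 3.3, the lemma holds for étale $D$.

**Step 2: the general case.** In Lemma 2.1, $t\omega$ is an eigengenerator for $D_0$, and $t(Y)=\log(1+Y)=p^n\nabla$. Since $\nabla-k\sim\nabla$, the degrees for $D$ and $D_0$ agree. Any two filtrations have a common splitting basis. So the degree depends only on $W$. It is additive, and we may assume that $W$ is absolutely irreducible.

Let $J_m$ be the unramified representation given by a unipotent Jordan block of size $m$. A power of Frobenius is scalar on $W$, so the only subobjects of $W\otimes J_m$ are the $W\otimes J_i$.

Choose $m$ so that the Newton number of $W\otimes J_m$ is an integer. Choose a filtration with two consecutive jumps and this Hodge number, in general position with respect to the subobjects. If its middle step has dimension $c$, it meets the $i$-th subobject in dimension
$$\max(0,c-r(m-i))\le ci/m.$$
So the filtration is weakly admissible. By Step 1, $m$ times the degree for $W$ is zero. ∎

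Since $\iota X\sim-X$, Lemma 3.4 allows us to drop $\iota$ from Lemma 3.2:
$$f(\ell,\omega)\,f(\ell',\omega')\sim(-1)^r\operatorname{sg}(D)\,\langle\ell,\ell'\rangle(0).\tag{3.4}$$

## 4. The sign of a symplectic module

Let $L$ be a Lagrangian in a non-degenerate quadratic space of dimension $2m$. Choose a basis $x_i$ of $L$ and vectors $y_j$ with $(x_i,y_j)=\delta_{ij}$. Then
$$z(L)=x_1\wedge y_1\wedge\dots\wedge x_m\wedge y_m$$
depends only on $L$. Any other Lagrangian is obtained from a suitable hyperbolic basis by exchanging some $x_i$ with $y_i$. Hence
$$z(L')=(-1)^{\dim L/(L\cap L')}z(L).\tag{4.1}$$

Let $D$ be a pole-free symplectic de Rham module of rank $2m$. Put $\omega_D=e_1\wedge e_1'\wedge\dots\wedge e_m\wedge e_m'$ for any symplectic basis. Choose a generator $\ell$ of $\mathcal L(D)$ whose value at $X=0$ is $z(H^1_f(D))$, formed with the pairing $(\ ,\ )$ of (P2). Define
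$$s(D)=\operatorname{lt}f(\ell,\omega_D),\qquad\mathfrak d(D)=s(D)\,\hat\varepsilon(D).$$
These germs do not depend on $\ell$, because $u\sim u(0)$ for $u\in\mathcal H^\times$. They are multiplicative in orthogonal sums. We shall prove that $\mathfrak d(D)=1$.

**Proposition 4.1.** *In the situation of Theorem C with $K=\mathbb Q_p$, we have $s(V)/s(V')=(-1)^{\delta(T,T')}$.*

*Proof.* Rescaling $(\ ,\ )$ does not change the ratio, so we may use the Tate pairing itself. Put $M=T/\varpi$.

Represent $R\Gamma(\mathbb Q_p,T)$ by a minimal free complex $P^0\xrightarrow{\partial}P^1\xrightarrow{\partial}P^2$, so that $P^i/\varpi=H^i(M)$. Represent the cup product by a pairing of complexes. Since $p$ is odd, we may symmetrise it. It is perfect in each degree, because it is so modulo $\varpi$. Thus $P^1$ is a unimodular quadratic lattice, and $P^2$ is dual to $P^0$.

Let $\tilde L\subset P^1$ consist of the cocycles with class in $H^1_f(T)$. It is saturated and isotropic. Since $H^0(V)=0$, its rank is $h^0(M)+m$, which is half the rank of $P^1$. Its reduction is $L(T)$.

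Choose a basis $a_i$ of $P^0$, with dual basis $a_i^*$ of $P^2$. Then
$$\zeta_T=z(\tilde L)\otimes(\textstyle\bigwedge a_i)^{-1}\otimes(\bigwedge a_i^*)^{-1}$$
generates $\det(P[1])=\mathcal L(T)/X$ and does not depend on the $a_i$. By (4.1),
$$\bar\zeta_{T'}=(-1)^{\delta(T,T')}\bar\zeta_T\quad\text{in }\mathcal L(M)/X.$$

Over $E$, extend the vectors $x_i=\partial a_i$ to a basis of $\tilde L\otimes E$, and then to a hyperbolic basis $x_i,y_i$. We have $\partial y_i=\pm a_i^*$ for $i\le h^0(M)$, with a universal sign, and $\partial$ kills the other basis vectors of $P^1\otimes E$. Hence $\zeta_T=\pm z(H^1_f(V))$, with a sign depending only on $h^0(M)$ and $m$. This sign is the same for $T$ and $T'$.

Lift $\zeta_T,\zeta_{T'}$ to generators $\ell,\ell'$ of $\mathcal L(T),\mathcal L(T')$. Then $\bar\ell'=u\bar\ell$, where $u\in\mathbb F[[X]]^\times$ and $u(0)=(-1)^{\delta(T,T')}$. Both integral overconvergent modules have symplectic bases, and their wedges have the same reduction. Now apply Lemma 3.3. ∎

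**Proposition 4.2.** *The germ $\mathfrak d(D)$ depends only on the isomorphism class of the Weil–Deligne representation $W$ of $D$.*

*Proof.* Two symplectic forms on $W$ differ by a self-adjoint automorphism. Over $\bar{\mathbb Q}_p$ this automorphism has a square root that is a polynomial in it. So the two forms are isomorphic.

Two self-dual filtrations are split by a common symplectic basis. It therefore suffices to change the weights of one hyperbolic pair $v,v'$ from $(k,1-k)$ to $(k+1,-k)$. Call the two modules $D$ and $D'$. Their intersection $D_0$ has weights $(k+1,1-k)$ on this pair.

The modules $D$ and $D'$ have the same $\widetilde D$ and the same $\omega_D$. Their maps $\kappa$ and their Iwasawa pairings agree on $H(D_0)$. By Lemma 2.1,
$$(\nabla-k)\mathcal L(D)=\mathcal L(D_0)=(\nabla+k)\mathcal L(D').$$

*Case $k\neq0$.* The three modules have the same $H^1$. By (P4) they have the same $H^1_f$. If $\ell$ is a normalised generator for $D$, then $-\frac{\nabla-k}{\nabla+k}\ell$ is one for $D'$. So $s(D')=-s(D)$. The positive weight of the pair changes by one, so also $\hat\varepsilon(D')=-\hat\varepsilon(D)$.

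*Case $k=0$.* Here $\mathcal L(D)=\mathcal L(D')$ and $\hat\varepsilon(D)=\hat\varepsilon(D')$. Localise at $(X)$. Then $H(D_0)$ has colength one in both $H(D)$ and $H(D')$.

Choose a basis $a,b,x_2,y_2,\dots,x_m,y_m$ of $H(D_0)$ such that $a,b$ lift $\exp v,\exp v'$, and $a,b,x_2,\dots,x_m$ lift a basis of $H^1_f(D_0)$. The class $\exp v$ dies in $H^1(D)$, and $\exp v'$ dies in $H^1(D')$. Hence:

* $H(D)$ has basis $a/X,\ b,\ x_i,\ y_i$, and $H^1_f(D)$ is spanned by $b$ and the $x_i$.
* $H(D')$ has basis $a,\ b/X,\ x_i,\ y_i$, and $H^1_f(D')$ is spanned by $a$ and the $x_i$.

In particular $\langle a,y_i\rangle$, $\langle b,y_i\rangle$ and $\langle a,b\rangle$ vanish at $X=0$. Put
$$\lambda=(\langle a,b\rangle/X)(0),\qquad\mu=\det\bigl(\langle x_i,y_j\rangle(0)\bigr).$$
On $H^1(D)$, symmetry gives $(b,a/X)=(a/X,b)=\lambda$. On $H^1(D')$, sesquilinearity gives $(a,b/X)=-\lambda$. So $z(H^1_f(D))$ and $z(H^1_f(D'))$ are the values at $0$ of
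$$(\lambda\mu)^{-1}\,b\wedge\frac aX\wedge x_2\wedge y_2\wedge\cdots\quad\text{and}\quad(-\lambda\mu)^{-1}\,a\wedge\frac bX\wedge x_2\wedge y_2\wedge\cdots.$$
These two elements are equal. Hence $s(D)=s(D')$. ∎

Every symplectic $W$ admits a self-dual filtration. So $\mathfrak d(W)$ is defined for every pole-free symplectic $W$.

**Proposition 4.3.** *If $U\subset W$ is a pole-free isotropic subrepresentation, then $\mathfrak d(W)=\mathfrak d(U^\perp/U)$. In particular $\mathfrak d(U\oplus U^\vee)=1$.*

*Proof.* Choose $D$ with Weil–Deligne representation $W$, and give all subquotients the induced filtrations. Write $U$ also for the resulting submodule of $D$. Then $D$ has graded pieces $U$, $D_1=U^\perp/U$ and $U^\vee$, all pole-free. Let $k_1,\dots,k_r$ be the weights of $U$, and let $a$ of them be positive.

Let $L'\subset H^1(U^\perp)$ be the preimage of $H^1_f(D_1)$. It is Lagrangian in $H^1(D)$. By exactness, its intersection with $H^1_f(D)$ is $H^1_f(U^\perp)$, which has codimension $r-a$ in $H^1_f(D)$. Thus
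$$z(H^1_f(D))=(-1)^{r-a}z(L').$$

The element $z(L')$ is obtained by interleaving dual bases of $H^1(U)$ and $H^1(U^\vee)$, and appending $z(H^1_f(D_1))$. The element $\omega_D$ is obtained in the same way from dual bases of $U$ and $U^\vee$, and $\omega_{D_1}$. The two reordering signs cancel. Multiplicativity and (3.4) give
$$s(D)/s(D_1)=(-1)^{r-a}(-1)^r\operatorname{sg}(U)=(-1)^a\operatorname{sg}(U).$$

On the other side,
$$\varepsilon(W)=\varepsilon(W^{\rm ss})\det(-\varphi\mid W^I/\ker N),$$
where $W^{\rm ss}$ has $N=0$. If $\beta$ is the symplectic form, then $\beta(x,Ny)$ is a non-degenerate $\varphi$-invariant symmetric form on $W^I/\ker N$. So the eigenvalues other than $\pm1$ occur in inverse pairs. Since $N$ is injective on $W_{(1)}$, the determinant is $(-1)^{\dim W_{(1)}}$.

As $U$ is pole-free, $\dim U_{(1)}=\dim U_{(1/p)}=\dim(U^\vee)_{(1)}$. So this determinant is the same for $D$ and $D_1$. Therefore $\varepsilon(D)/\varepsilon(D_1)=\det\mathrm{WD}(U)(-1)$.

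The weights $k_i$ and $1-k_i$ contribute $(-1)^{\sum k_i-a}$ to $\hat\varepsilon$. By (2.3), $\hat\varepsilon(D)/\hat\varepsilon(D_1)=(-1)^a\operatorname{sg}(U)$ as well. ∎

## 5. Proof of Theorem C

Induction from $K$ to $\mathbb Q_p$ preserves self-dual lattices and pole-freeness. It preserves $\delta$, by Shapiro's lemma. It multiplies $\hat\varepsilon$ by a sign depending only on $K$ and the rank. So by Proposition 4.1, the formula of Theorem C is equivalent to
$$\mathfrak d(\operatorname{Ind}_K^{\mathbb Q_p}V)=\mathfrak d(\operatorname{Ind}_K^{\mathbb Q_p}V').\tag{5.1}$$
It thus suffices to prove that $\mathfrak d=1$ identically. We begin with induced characters.

**Proposition 5.1.** *Let $K/\mathbb Q_p$ be finite, and let $K'/K$ be a quadratic field extension with character $\eta$. Let $\xi$ be a smooth character of $K'^\times$ with $\xi|_{K^\times}=\eta|\cdot|_K$. Then $\mathfrak d(\operatorname{Ind}_{K'}^{\mathbb Q_p}\xi)=1$.*

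*Proof.* The representation is symplectic, since $\det\operatorname{Ind}_{K'}^K\xi=|\cdot|_K$. It is pole-free, since its Frobenius eigenvalues have complex modulus $p^{-1/2}$. Write $\mathfrak d(\xi)$ for its invariant.

**Step 1: globalisation.** By weak approximation and Krasner's lemma, there are a totally real field $F$ and a CM quadratic extension $F'$ with $F\otimes\mathbb Q_p=K$ and $F'\otimes\mathbb Q_p=K'$. Let $\Phi$ be any CM type of $F'$. We also regard it as a set of embeddings $\alpha:K'\to\bar{\mathbb Q}_p$.

There is a Hecke character of $F'$ with the following restrictions:

* $\eta_{F'/F}|\cdot|$ on the idèle class group $C_F$;
* $\xi$ on $K'^\times$;
* $\prod_{\alpha\in\Phi}\alpha$ on $F_\infty'^\times$.

To construct it, first extend $\eta_{F'/F}|\cdot|$ to $C_{F'}$ in any way. The required correction is a character of the compact group $(F_\infty'^\times\times K'^\times)/(F_\infty^\times\times K^\times)$. This group embeds in $C_{F'}/C_F$, as one sees by applying $x\mapsto x/\bar x$. So the correction extends.

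Let $\Psi$ be the associated $p$-adic character. Its component at $p$ is $\xi\prod_{\alpha\in\Phi}\alpha$, whose Weil–Deligne character is $\xi$. The representation $\operatorname{Ind}_{F'}^F\Psi$ has cyclotomic determinant. It belongs to a Hilbert newform of parallel weight two and trivial central character.

**Step 2: congruences.** Suppose that two pairs $(\xi,\Phi)$ and $(\xi',\Phi')$ satisfy
$$\xi\prod_{\alpha\in\Phi}\alpha\equiv\xi'\prod_{\alpha\in\Phi'}\alpha\pmod\varpi.\tag{5.2}$$
Take $\Psi,\Psi'$ as in Step 1. The Teichmüller lift of the reduction of $\Psi'/\Psi$ is trivial on $C_F$ and on $K'^\times$. Dividing $\Psi'$ by it, we may assume that $\Psi\equiv\Psi'$.

After scaling one pairing by a unit, the two induced lattices over $F$ have isometric reductions. By (G3), both satisfy the $p$-parity conjecture. Then (G1) and (G2) give the formula of Theorem C at the unique place of $F$ above $p$. By (5.1), $\mathfrak d(\xi)=\mathfrak d(\xi')$.

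**Step 3: $\mathfrak d(\xi)$ is independent of $\xi$.** Fix $\alpha\in\Phi$, and let $\Phi'$ be obtained by replacing $\alpha$ by its conjugate. Let $\nu(x)$ be the Teichmüller lift of the reduction of $\alpha(x/\bar x)$.

For every $\xi$, the pairs $(\xi,\Phi)$ and $(\xi\nu,\Phi')$ satisfy (5.2). By Proposition 4.2, $\mathfrak d$ does not depend on the CM type. We may therefore iterate, and $\mathfrak d(\xi\nu^j)=\mathfrak d(\xi)$ for all $j\geq0$.

By Hilbert 90, $K'^\times/K^\times$ is the group of elements of norm one. The kernel of reduction on this group is pro-$p$. So every character $K'^\times/K^\times\to\bar{\mathbb F}_p^\times$ is a power of $\bar\nu$. Hence, for any $\xi'$, the pairs $(\xi',\Phi)$ and $(\xi\nu^j,\Phi)$ satisfy (5.2) for some $j$.

**Step 4: one value of $\xi$.** Suppose that $\eta(-1)=1$. Write $\eta|\cdot|_K=\mu^2$ and take $\xi=\mu\circ N_{K'/K}$. Then $\operatorname{Ind}_{K'}^K\xi=\mu\oplus\mu^\vee$, so $\mathfrak d(\xi)=1$ by Proposition 4.3. This covers unramified $K'/K$.

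Suppose that $\eta(-1)=-1$. Then $K'/K$ is tamely ramified, and we take $\xi$ tame. The character $\xi(\bar x/x)$ is trivial on units. It equals $-1$ on a uniformiser with $\bar x=-x$. Hence $\operatorname{Ind}_{K'}^K\xi$ is irreducible and invariant under the unramified quadratic twist. It is therefore also induced from the unramified quadratic extension of $K$, and the previous case applies. ∎

**Theorem 5.2.** *Every pole-free symplectic Weil–Deligne representation $W$ of $\mathbb Q_p$ has $\mathfrak d(W)=1$.*

*Proof.* Let $U\subset W$ be a minimal non-zero pole-free subrepresentation. Then $U\cap U^\perp$ is $U$ or $0$. So $U$ is isotropic or an orthogonal summand. By Proposition 4.3 and induction on the dimension, we may assume that $U=W$.

An irreducible subrepresentation of $W$ has $N=0$. It is not the trivial character, because $N$ is injective on $W_{(1)}$. It is therefore pole-free unless it is $|\cdot|$. So there are two cases.

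*Case 1: $W$ is irreducible.* Then $W\otimes|\cdot|^{-1/2}$ has trivial determinant, hence finite image. We use the symplectic form of Brauer induction [Ma, Part III]. It writes a representation of a finite group with an invariant non-degenerate alternating form as a $\mathbb Z$-linear combination of induced representations. Each is induced either from $\theta\oplus\theta^{-1}$ with $\theta$ a character, or from an irreducible two-dimensional representation with generalised quaternion image.

Twist back by $|\cdot|^{1/2}$. Terms of the first kind have $\mathfrak d=1$ by Proposition 4.3. Terms of the second kind have $\mathfrak d=1$ by Proposition 5.1.

*Case 2: every irreducible subrepresentation is $|\cdot|$.* Then $W_{(1)}\ne0$, so there is $v\ne0$ in $W^I$ with $\varphi v=v$. The last non-zero vector $N^jv$ spans a copy of $|\cdot|^j$, so $j=1$. The span of $v$ and $Nv$ is pole-free, hence equals $W$. Thus $W$ is the Weil–Deligne representation of a split Tate curve.

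Let $T$ be the Tate module of the Tate curve with parameter $p^p$. Then $T/p=\mathbb F_p\oplus\mu_p$, and $L(T)=H^1(\mathbb Q_p,\mu_p)$ has dimension two.

Let $T'=\mathbb Z_p(\lambda)\oplus\mathbb Z_p(\lambda)^\vee$, where $\lambda\ne1$ is unramified and $\lambda\equiv1\pmod p$. By (2.1), $L(T')$ meets $H^1(\mathbb Q_p,\mu_p)$ in a line. So $\delta(T,T')=1$. Also $\hat\varepsilon(T)=-1$ and $\hat\varepsilon(T')=1$. Propositions 4.1 and 4.3 give $\mathfrak d(W)=\mathfrak d(T'[1/p])=1$. ∎

This proves Theorem C.

## 6. The global theorems

We use the following standard lattice construction.

**Lemma 6.1.** *Let $V$ be a representation of a compact group with a perfect symmetric or alternating pairing, equivariant up to a character. After enlarging $E$, there is a self-dual stable lattice with reduction $M_0\perp(U\oplus U')$. Here $U$ and $U'$ are isotropic and dual to each other, and $M_0$ is an orthogonal sum of pairwise non-isomorphic absolutely simple modules.*

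*Proof.* Take a stable lattice $T$ that is maximal among those contained in their duals $T^\#$. If $T^\#/T$ had exponent $\varpi^a$ with $a\ge2$, then $T+\varpi^{a-1}T^\#$ would be a larger such lattice. So $\varpi T^\#\subset T$. Over $E(\varpi^{1/2})$, the lattice $T+\varpi^{1/2}T^\#$ is self-dual. Rename it $T$, and rename the new uniformiser $\varpi$.

Enlarge $\mathbb F$, and choose an isotropic submodule $U\subset T/\varpi$ that is maximal over $\bar{\mathbb F}_p$. Every simple submodule of $M_0=U^\perp/U$ is then non-degenerate and splits off. No two summands are isomorphic, since their sum would contain an isotropic graph.

Write $T=T_0\perp(T_+\oplus T_-)$, where $T_\pm$ are isotropic and $T_+$ lifts $U$. The lattice
$$\varpi^{-1/3}T_+\oplus T_0\oplus\varpi^{1/3}T_-$$
is stable and self-dual. All off-diagonal blocks of the action on it are divisible by $\varpi^{1/3}$. So its reduction has the required form. ∎

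The summands of $M_0$ are exactly the self-dual constituents of $\bar V^{\rm ss}$ of odd multiplicity.

### Proof of Theorem B

Part (2) follows by applying part (1) to $V\oplus V'$.

For (1), Lemma 6.1 gives a self-dual lattice $T$ whose reduction is $M=U\oplus U^\vee$, with both summands isotropic. This $U$ need not be semisimple.

For each finite $v$, choose a lift $\tilde U_v$ of $U|_{G_{K_v}}$, enlarging $E$ if necessary.

* If $v\nmid p$ and $T$ is unramified at $v$, take an unramified lift.
* For the other $v\nmid p$, a lift exists by [CHT, §2.4.4].
* For $v\mid p$, a crystalline lift exists by [EG, Theorem 1.2.2]. Twist it by an unramified character congruent to $1$, so that $\tilde U_v\oplus\tilde U_v^\vee$ is pole-free.

Put $T'_v=\tilde U_v\oplus\tilde U_v^\vee$ and $L'_v=L(T_v')$. Let $a_v$ be as in (2.1). Then $\mathrm{Sel}_{L'}(M)$ is the sum of a Selmer group for $U$ and its dual Selmer group. The Greenberg–Wiles formula and (2.1) give
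$$\dim\mathrm{Sel}_{L'}(M)-h^0(K,M)\equiv\sum_{v\mid p}a_v+\sum_{v\mid\infty}h^0(K_v,U)\pmod2.$$
By Theorem C, (G2) and (2.1),
$$(-1)^{\delta(T_v,T'_v)}=\hat\varepsilon(V_v)\,(-1)^{a_v}\det U_v(-1).$$
Insert these two formulas in (G1), and use the reciprocity law $\prod_v\det U_v(-1)=1$. We obtain
$$(-1)^{\dim H^1_f(K,V)}=\prod_{v\nmid\infty}\hat\varepsilon(V_v)\prod_{v\mid\infty}(-1)^{h^0(K_v,U)}\det U_v(-1).$$
Each archimedean factor equals $(-1)^{\dim U}$. So the right side is $w(V)$. ∎

### Proof of Theorem A

Put
$$e(\tau)=w(A/K,\tau)(-1)^{\langle\tau,\mathcal X_p(A/F)\rangle}.$$
This is multiplicative in $\tau$. It is invariant under $\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$, because $\mathcal X_p$ is defined over $\mathbb Q_p$ and root numbers are Galois invariant (Rohrlich; see [DD, Proposition A.2(5)]).

For a self-dual virtual representation $\tau$, let $[\tau]$ be the formal sum modulo $2$ of the self-dual simple $\bar{\mathbb F}_p[G]$-modules in its reduction. If $\tau$ is orthogonal and $[\tau]=0$, then $\bar\tau^{\rm ss}$ has the form $S\oplus S^*$. Theorem B(1) then applies to $V_p(A)\otimes\tau$. So for orthogonal $\tau$, the sign $e(\tau)$ depends only on $[\tau]$.

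By Lemma 6.1, if $\tau$ is orthogonal then $[\tau]$ involves only orthogonal simple modules. If $\tau$ is of alternating type, it involves only simple modules of alternating type.

Let $\phi$ be an orthogonal simple module. Its Brauer lift [Se, §18.4] is a self-dual virtual character with reduction $\phi$. Let $\alpha_\phi$ be the sum of the orthogonal irreducibles that occur in this lift with odd multiplicity. Separating the two types gives $[\alpha_\phi]=\phi$. Hence, for orthogonal $\tau$,
$$e(\tau)=\prod_{\phi\in[\tau]}e(\alpha_\phi).\tag{6.1}$$

**Part (3).** The group $Q$ acts trivially on every simple module. So the $\alpha_\phi$ may be formed for $G/Q$, and (6.1) gives the result.

**Part (2).** The map $\phi\mapsto\alpha_\phi$ is Galois equivariant. So $e(\alpha_\phi)$ is constant on each Frobenius orbit. Such an orbit corresponds to a self-dual simple $\mathbb F_p[G]$-module, whose projective cover $P$ over $\mathbb Z_p[G]$ is self-dual. By Brauer reciprocity, the total multiplicity of the orbit in $\bar\tau$ is $\langle\tau,P\otimes\mathbb Q_p\rangle$. This is even by assumption, so (6.1) gives $e(\tau)=1$.

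**Part (1).** Let $\tau\in\mathbf T_{\Theta,p}$. Write $\tau=\tau_o\oplus\tau_s$, where $\tau_s$ collects the irreducible constituents of alternating type. Then $\tau_o$ is orthogonal.

An irreducible $\mathbb Q_p[G]$-module with constituents of alternating type has trivial regulator constants [DD, Corollary 2.25]. It follows that $\langle\tau_s,\varrho\rangle$ is even for every $\mathbb Q_p[G]$-module $\varrho$. Also $w(A/K,\tau_s)=1$ (Rohrlich, Sabitova; see [DD, Proposition A.2(4)]). So $e(\tau_s)=1$ and $\tau_o\in\mathbf T_{\Theta,p}$.

By part (2), it remains to show that $\operatorname{ord}_p\mathcal C_\Theta(P\otimes\mathbb Q_p)$ is even for every self-dual projective $P$. An isomorphism $P\cong P^*$ gives a perfect invariant form $b$ on $P$. For $H\le G$, projectivity implies that the norm $N_H:P_H\to P^H$ is an isomorphism. For $y\in P^H$ we have
$$|H|^{-1}b(N_Hx,y)=b(x,y).$$
The right side is a perfect pairing on $P_H\times P^H$. So $|H|^{-1}b$ is perfect on $P^H$, and every factor of $\mathcal C_\Theta$ is a unit. ∎

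**Remark 6.2.** Take $p=3$ and $G=\mathrm{GL}_2(\mathbb Z/9)$. According to [DD, Example 4.8], there are Galois conjugate six-dimensional orthogonal irreducibles $\tau_1,\tau_2$ with $\mathcal C_\Theta(\tau_1\oplus\tau_2)=1$ for all $\Theta$. Choose an orthogonal $\alpha$ inflated from $\mathrm{GL}_2(\mathbb F_3)$ with $[\alpha]=[\tau_1]$. Then Theorem A(2) applies to $\tau_1\oplus\alpha$, which lies in no $\mathbf T_{\Theta,3}$.

### Proof of Corollary D

Let $V$ be the self-dual twist of the Galois representation of the newform, and let $F$ be the base field. By local–global compatibility (see [Sk]), $V$ is de Rham above $p$ and $w(V)$ is the sign of the functional equation. It is pole-free, because the $L$-factor of a unitary generic representation has no pole at the centre.

If $\bar V$ is reducible over $\bar{\mathbb F}_p$, then $\bar V^{\rm ss}=\theta\oplus\theta^\vee$ for a character $\theta$, and Theorem B(1) applies.

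Otherwise we use the standard congruence to weight two. Take a quaternion algebra over $F$ that is split at all finite places and at exactly $i$ real places, where $i\in\{0,1\}$ and $i\equiv[F:\mathbb Q]\pmod 2$. Let $S$ be the Shimura set or curve of its adjoint group. Choose a level that is neat, small enough to contain the form, and acts trivially on the weight lattice modulo $\varpi$.

Let $\mathfrak m$ be the maximal ideal of the Hecke algebra attached to $\bar V$. By Jacquet–Langlands, $H^i(S,\mathbb F)_{\mathfrak m}\ne0$. Since $\bar V$ is irreducible, the other degrees vanish after localising at $\mathfrak m$. So $H^i(S,\mathcal O)_{\mathfrak m}$ is non-zero and torsion-free.

Hence $\bar V$ also comes from a newform of parallel weight two and trivial central character. Now apply (G3) and Theorem B(2). ∎

## References

* [BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Abelian surfaces over totally real fields are potentially modular*, Publ. Math. IHÉS 134 (2021).
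* [BD] L. A. Betts, V. Dokchitser, *Finite quotients of $\mathbb Z[C_n]$-lattices and Tamagawa numbers of semistable abelian varieties*, arXiv:1405.3151.
* [Be] L. Berger, *Équations différentielles $p$-adiques et $(\varphi,N)$-modules filtrés*, Astérisque 319 (2008).
* [BKNO] A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, *A local sign decomposition for symplectic self-dual Galois representations of rank two*, arXiv:2508.17776.
* [CC] F. Cherbonnier, P. Colmez, *Théorie d'Iwasawa des représentations $p$-adiques d'un corps local*, J. Amer. Math. Soc. 12 (1999).
* [Ce] K. Česnavičius, *The $p$-parity conjecture for elliptic curves with a $p$-isogeny*, J. reine angew. Math. 719 (2016).
* [CFKS] J. Coates, T. Fukaya, K. Kato, R. Sujatha, *Root numbers, Selmer groups, and non-commutative Iwasawa theory*, J. Algebraic Geom. 19 (2010).
* [CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*, Publ. Math. IHÉS 108 (2008).
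* [Co] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
* [DD] T. Dokchitser, V. Dokchitser, *Regulator constants and the parity conjecture*, Invent. Math. 178 (2009); arXiv:0709.2852.
* [DD2] T. Dokchitser, V. Dokchitser, *Root numbers and parity of ranks of elliptic curves*, J. reine angew. Math. 658 (2011).
* [EG] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215.
* [GJS] S. Garai, S. Jha, S. Shekhar, *$p$-parity conjecture for Panchishkin Galois representations*, arXiv:2611.08316.
* [IN] T. Ishida, K. Nakamura, *Local $\varepsilon$-conjecture and $p$-adic differential equations*, arXiv:2302.09744.
* [KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. 27 (2014).
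* [LR] T. de La Rochefoucauld, *Invariance of the parity conjecture for $p$-Selmer groups of elliptic curves in a $D_{2p^n}$-extension*, arXiv:1002.0554.
* [Ma] J. Martinet, *Character theory and Artin $L$-functions*, in *Algebraic Number Fields*, Academic Press, 1977.
* [MR] B. Mazur, K. Rubin, *Finding large Selmer rank via an arithmetic theory of local constants*, Ann. of Math. 166 (2007).
* [Na1] K. Nakamura, *Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring*, J. Inst. Math. Jussieu 13 (2014).
* [Na2] K. Nakamura, *Local $\varepsilon$-isomorphisms for rank two $p$-adic representations of $\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ and a functional equation of Kato's Euler system*, Camb. J. Math. 5 (2017).
* [Ne1] J. Nekovář, *Compatibility of arithmetic and algebraic local constants (the case $\ell\ne p$)*, Compos. Math. 151 (2015).
* [Ne2] J. Nekovář, *Compatibility of arithmetic and algebraic local constants, II: the tame abelian potentially Barsotti–Tate case*, Proc. London Math. Soc. 116 (2018).
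* [Se] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.
* [Sk] C. Skinner, *A note on the $p$-adic Galois representations attached to Hilbert modular forms*, Doc. Math. 14 (2009).
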